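\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Int}{Int}
\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\SC}{\mathrm{sc}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\LG}{{}^{\mathsf L}\tilde G}
\newcommand{\LT}{{}^{\mathsf L}\tilde T}
\newcommand{\Into}{\hookrightarrow}
\newcommand{\Onto}{\twoheadrightarrow}
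\newcommand{\defined}[1]{\underline{#1}}

\begin{document}

\title{The L-group of an arbitrary covering group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an L-group to every adelic cover of a quasisplit reductive group over a global field, of degree prime to the characteristic. The cover need not come from $K_2$ or from \'etale cohomology. The L-group is characterized by three axioms, is functorial for well-aligned homomorphisms, and parameterizes the spherical representations at almost every place. The main step is to show that every reciprocity law between two tori is a Hilbert pairing outside finitely many places. For Brylinski--Deligne covers of split groups we recover Weissman's L-group. For nonsplit groups we show that his L-group, unlike ours, is not an invariant of the covering group.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a quasisplit reductive group over a global field $F$ with adele ring $\A$. Fix a finite subgroup $C\subset\CC^\times$ whose order $N$ is invertible in $F$. A \defined{cover} of $G$ will mean a central extension of locally compact groups
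$$C\Into\tilde G\Onto G(\A),$$
endowed with a splitting $\sigma$ over $G(F)$, in which the preimages $\tilde G_v$ of the groups $G(F_v)$ commute with one another. This is the setting in which one speaks of genuine automorphic representations and their local components.

Weissman \cite{W15,W18a} constructs an L-group from a Brylinski--Deligne extension of $G$ by $K_2$ \cite{BD} and an integer $n$ with $\mu_n\subset F$. Zhao \cite{Zhao} constructs one, more generally, from an \'etale $4$-cocycle on $BG$; this includes the covers of Kaletha \cite{Kal}. Le and Zhao \cite[Theorem B.1.15]{LZ} identify the two constructions for split groups. In each case the input is an algebraic object from which a cover is derived. Not every cover arises this way (\S\ref{exotic}), and different objects can give the same cover. We remove the algebraic input.

\begin{mainthm}
Let $\tilde G$ be any cover of $G$.
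\begin{enumerate}
\item The cover determines a pinned complex reductive group $\tilde G^\vee$ with Galois action. For a Brylinski--Deligne cover this is the dual group of \cite{W15}.
\item There is an extension $\tilde G^\vee\Into\LG\Onto\W_F$ of the Weil group satisfying the axioms of Definition \ref{axioms}, and it is unique up to equivalence. Modulo conjugation by the center of $\tilde G^\vee$, the equivalence is unique up to a finite group of classes that are trivial at almost all places. This group vanishes if $G$ splits over a cyclic extension.
\item $\LG$ is contravariantly functorial for well-aligned homomorphisms, and compatible with Levi subgroups.
\item For almost all $v$, the irreducible genuine spherical representations of $\tilde G_v$ are in canonical bijection with the conjugacy classes of unramified parameters $\W_v\to\LG$.
\end{enumerate}
\end{mainthm}

These assertions are Proposition \ref{dual} with \S\ref{BDcase}, Theorem \ref{main}, Proposition \ref{funct} and Theorem \ref{satake}. Theorem \ref{local} treats finite covers over a nonarchimedean local field.

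For Brylinski--Deligne covers of split groups, $\LG$ is the Weil form of the L-group of \cite{W18a}. For nonsplit groups no L-group depending only on the cover can always agree with Weissman's. Proposition \ref{counter} gives a Brylinski--Deligne double cover over $\QQ$ which is trivial as a cover, but to which \cite{W15} attaches an L-group inequivalent to that of Langlands.

\subsection*{Method}
The dual group requires a bilinear form on cocharacters. We extract it from the commutator pairing by Theorem \ref{recip}, a uniqueness theorem for reciprocity laws. Unlike Moore's \cite{Moore}, it assumes no Steinberg relation. Its proof uses Kummer theory and Chebotarev's theorem in the manner of the support problem \cite{CRS,KP}.

We then construct a canonical splitting over the modified coroots, and use it to twist the Langlands action on $\tilde G^\vee$. For Brylinski--Deligne covers of split groups, Gan and Gao \cite{GG,Gao} computed how the parameter of a genuine character acts on the dual group. We turn their formula into a definition. For groups involving $SU_3$ the splitting needs a correction by Weil indices, akin to the use of Bender's theorem in \cite[\S4.4]{W15}.

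\subsection*{Scope}
As in \cite{W15}, and unlike \cite{Zhao}, we assume that $G$ is quasisplit. The Weil group cannot in general be replaced by the Galois group (Example \ref{noGal}). We do not compute the difference between our L-group and Weissman's for all nonsplit groups.

\section*{Notation}
\begin{description}
\item[$\Gal_F,\W_F$] The Galois and Weil groups. We fix embeddings $\bar F\Into\bar F_v$ of separable closures, giving $\Gal_v\to\Gal_F$ and $\W_v\to\W_F$.
\item[$TU$] A Borel subgroup of $G$ over $F$, with maximal torus $T$.
\item[$Y,\Delta$] The cocharacter lattice of $T$ and the simple roots, over $\bar F$.
\item[$\Omega,\Omega_v$] The absolute Weyl group and its subgroup fixed by $\Gal_v$.
\item[$\M$] The Galois module $\Hom(\mu_N(\bar F),C)$, written additively.
\item[$(\ ,\ )_2$] The quadratic Hilbert symbol, local or adelic.
\end{description}
Characters are continuous homomorphisms to $\CC^\times$. A character or representation is genuine if $C$ acts through $C\subset\CC^\times$. A torus is induced if it is a product of tori $\Res_{L/F}\mathbb G_m$.

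\section{Covering groups}

\subsection{Covers}
Covers pull back along homomorphisms of $F$-groups. On $T(\A)$ there is the commutator pairing $c(t,t')=\tilde t\tilde t'\tilde t^{-1}\tilde t'^{-1}$, where tildes denote arbitrary lifts. A cover splits uniquely over $U(F_v)$ and over root subgroups \cite[Appendix I]{MW}.

The preimage of the finite adelic points is totally disconnected, so it has a compact open subgroup meeting $C$ trivially. This gives a splitting over $G_v^\circ=G(\OO_v)$ for almost all $v$. Another choice changes only finitely many of these splittings.

\subsection{Hilbert pairings}
Let $T_1,T_2$ be tori over a local field $k$, with cocharacter lattices $Y_1,Y_2$. Let $B\colon Y_1\otimes Y_2\to\M$ be Galois-equivariant. The Kummer maps, cup product and invariant map define the \defined{Hilbert pairing} $c_{B,k}$,
$$T_1(k)\times T_2(k)\to H^1(k,Y_1\otimes\mu_N)\times H^1(k,Y_2\otimes\mu_N)\to H^2(k,C\otimes\mu_N)\to C.$$
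For $T_1=T_2=\mathbb G_m$, the form is an invariant element $q\in\M$, and we write the pairing as $(a,b)^q$. If $q$ has order $n$, then $\mu_n\subset k$, and $(a,b)^q$ is the $n$th Hilbert symbol followed by an embedding $\mu_n\Into C$. For cocharacters defined over $k$,
\begin{equation}\label{splitc}
c_{B,k}(y_1(a),y_2(b))=(a,b)^{B(y_1,y_2)}.
\end{equation}
Hence $c_{B,k}$ determines $B$ if $k$ is nonarchimedean and splits both tori. For ideles of a global field, $(a,b)^q$ denotes the product of the local symbols.

\subsection{Subgroups of rank one}\label{rankone}
In a cover of $SL_2(k)$, let $\tilde e_\pm$ be the lifts of the root subgroups, and put
$$\tilde w(x)=\tilde e_+(x)\tilde e_-(-x^{-1})\tilde e_+(x),\qquad\tilde h(x)=\tilde w(x)\tilde w(1)^{-1}.$$
The Steinberg cocycle is $\tilde h(x)\tilde h(y)\tilde h(xy)^{-1}$. It determines the cover. We use two classical results.
\begin{enumerate}
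\item[(M1)] \cite{Moore} For every cover of $SL_2$ over a global field $K$, there is a unique $q\in\M^{\Gal_K}$ such that the Steinberg cocycle is $(x,y)^q$ at every place.
\item[(M2)] \cite{Moore,Deo} Let $G_1$ be quasisplit, simply connected and absolutely almost simple over a local field $k$. A topological central extension of $G_1(k)$ by $C$ splits if it splits over the $SL_2(k)$ of the highest root.
\end{enumerate}
For archimedean $k$ we use (M2) only for $SL_3$ and $SU_3$, where it is visible on fundamental groups.

Let $\alpha\in\Delta$, with field of definition $L$. Its coroot gives $h_\alpha\colon\Res_{L/F}\mathbb G_m\to T$. There are two cases.
\begin{description}
\item[Type I] $\alpha$ is orthogonal to its other Galois conjugates. Put $\beta=\alpha$, $K=L$ and $G_\alpha=SL_2$.
\item[Type II] $\alpha$ is adjacent to a unique conjugate $\alpha'$. Put $\beta=\alpha+\alpha'$ and let $K$ be its field of definition. Then $[L:K]=2$, and $G_\alpha$ denotes the quasisplit $SU_3$ for $L/K$.
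\end{description}
In both cases there is a homomorphism $\Res_{K/F}G_\alpha\to G$, and $G_\alpha$ contains the $SL_2$ of $\beta$ over $K$. By (M1) this $SL_2$ provides $q_\alpha\in\M^{\Gal_K}$. Write $n_\alpha$ for the order of $q_\alpha$. It is constant on Galois orbits.

Conjugation by $\tilde t\in\tilde T_v$ sends $\tilde w_\beta(x)$ to $\tilde w_\beta(\beta(t)x)$, by uniqueness of unipotent lifts. Therefore, at each place of $K$ over $v$,
\begin{equation}\label{conj}
\tilde t\,\tilde h_\beta(x)\,\tilde t^{-1}=(\beta(t),x)^{q_\alpha}\,\tilde h_\beta(x),\qquad
\tilde w_\beta(1)\,\tilde t\,\tilde w_\beta(1)^{-1}=\tilde t\,\tilde h_\beta(\beta(t)^{-1}).
\end{equation}
The same computation shows that rescaling $e_\pm$ changes neither $q_\alpha$ nor $\tilde h_\beta(x^{n_\alpha})$.

\section{Reciprocity laws for tori}

\begin{definition}
A \defined{reciprocity law} between $F$-tori $T_1,T_2$ is a continuous bimultiplicative map $c\colon T_1(\A)\times T_2(\A)\to C$ which is trivial on $T_1(F)\times T_2(F)$ and on $T_1(F_v)\times T_2(F_{v'})$ for $v\ne v'$.
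\end{definition}

By continuity, $c$ is the product of its local components $c_v$. The commutator pairing of a cover is a reciprocity law. So is $\prod_vc_{B,F_v}$, by the reciprocity law for the Brauer group.

\begin{thm}\label{recip}
For every reciprocity law $c$ there is a unique Galois-equivariant form $B\colon Y_1\otimes Y_2\to\M$ such that $c_v=c_{B,F_v}$ for almost all $v$. Equality holds at every $v$ whose decomposition group in the splitting field of $T_1\times T_2$ is cyclic. It holds at every $v$ if both tori are induced.
\end{thm}

We need a resolution due to Colliot-Th\'el\`ene and Sansuc \cite{CS}.

\begin{lemma}\label{res}
Let $T_1$ be split by a Galois extension with finite group $\Gamma$. There is an induced torus $P$ with a homomorphism $P\to T_1$, surjective on cocharacters, such that $P(F_v)\to T_1(F_v)$ is onto whenever $\Gamma_v$ is cyclic. For every finite set $S$ of places, the closure of $T_1(F)T_1(\A^S)$ in $T_1(\A)$ is open.
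\end{lemma}
\begin{proof}
Let $P$ have cocharacter lattice $\bigoplus_{J\subset\Gamma}\ZZ[\Gamma/J]\otimes Y_1^J$, summed over all subgroups, with $\Gamma$ acting on the first factors. Its map to $Y_1$ is onto on $J$-invariants for each $J$. So the kernel $Y'$ has $H^1(J,Y')=0$. Let $T'$ be the corresponding torus. If $\Gamma_v$ is cyclic, Tate--Nakayama duality and periodicity give
$$H^1(F_v,T')=\hat H^{-1}(\Gamma_v,Y')=H^1(\Gamma_v,Y')=0.$$
The last assertion holds because $P$ satisfies weak approximation and $P\to T_1$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{recip}]
Uniqueness follows from \eqref{splitc}. For existence, suppose first that both tori are induced. Put $M_1=Y_1\otimes\mu_N$ and $M_2=\Hom(Y_2,C)$, so that a form $B$ is the same as an equivariant map $M_1\to M_2$. Kummer theory and class field theory give
\begin{align*}
H^1(F,M_1)&=T_1(F)/T_1(F)^N,&H^1(F,M_2)&=\Hom(T_2(\A)/T_2(F),C),\\
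H^1(F_v,M_1)&=T_1(F_v)/T_1(F_v)^N,&H^1(F_v,M_2)&=\Hom(T_2(F_v),C),
\end{align*}
the right column by cup product. Thus $c$ defines homomorphisms
$$\Phi\colon H^1(F,M_1)\to H^1(F,M_2),\qquad\Phi_v\colon H^1(F_v,M_1)\to H^1(F_v,M_2),$$
with $\Phi(a)_v=\Phi_v(a_v)$. We must show that one map $M_1\to M_2$ induces them all. By weak approximation,
\begin{equation}\label{WA}
H^1(F,M_1)\to\prod_{v\in\Sigma}H^1(F_v,M_1)\quad\text{is onto for every finite set }\Sigma.
\end{equation}

Let $E/F$ be a finite Galois extension splitting $M_1$ and $M_2$. A class $a\in H^1(F,M_i)$ restricts to a $\Gal_F$-equivariant homomorphism $a_E\colon\Gal_E\to M_i$. Its kernel cuts out a Galois extension $E_a$ of $F$. Let $a\in H^1(F,M_1)$. If $v$ splits completely in $E_a$, then $a_v=0$, so $\Phi(a)_v=0$, so $v$ splits completely in $E_{\Phi(a)}$. By Chebotarev's theorem,
\begin{equation}\label{ker}
\ker a_E\subset\ker\Phi(a)_E.
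\end{equation}
If $a_E$ is onto, it follows that $\Phi(a)_E=f_a\circ a_E$ for a unique homomorphism $f_a\colon M_1\to M_2$, which is equivariant.

For every finite separable extension $E'/E$ there is a class $b$ with $b_E(\Gal_{E'})=M_1$. Indeed, choose distinct finite places $v_m$, for $m\in M_1$, which split completely in $E'$. By \eqref{WA} we can make $b_{v_m}$ the unramified homomorphism sending Frobenius to $m$.

Fix $a_0$ with $(a_0)_E$ onto, and put $f=f_{a_0}$. Given any $a$, choose $b$ as above for $E'=E_aE_{a_0}$. On $\Gal_{E'}$ we have $(a+b)_E=b_E$, and also $\Phi(a+b)_E=\Phi(b)_E$ by \eqref{ker}. Hence $f_{a+b}=f_b$. Subtracting gives $\Phi(a)_E=f_b\circ a_E$. The same argument applies to $a_0$ and shows that $f_b=f$.

Consequently $\Psi=\Phi-f_*$ takes values in the finite group $H^1(\Gal(E/F),M_2)$. Put $\Psi_v=\Phi_v-f_*$. By \eqref{WA}, the image of $\Psi$ maps onto $\prod_{v\in\Sigma}\operatorname{Im}\Psi_v$ for every finite $\Sigma$. So $\Psi_v=0$ for almost all $v$. Each $\Psi(a)$ is then an automorphic character of $T_2$ which is trivial at almost all places. It is trivial by weak approximation. Now \eqref{WA} gives $\Psi_v=0$ for all $v$.

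For general tori, choose $P_i\to T_i$ as in Lemma \ref{res}. The pullback of $c$ to $P_1\times P_2$ is given everywhere by a form $B_P$. Apply \eqref{splitc} at a finite place splitting all the tori. It shows that $B_P(y_1,y_2)=0$ if either $y_i$ maps to zero in $Y_i$. So $B_P$ descends to a form $B$ on $Y_1\otimes Y_2$. Then $c_v=c_{B,F_v}$ whenever both maps $P_i(F_v)\to T_i(F_v)$ are onto.
\end{proof}

\section{The dual group}\label{dualsec}

\subsection{The modified root datum}
Return to a cover $\tilde G$. Let $B\colon Y\otimes Y\to\M$ be the form attached to its commutator pairing by Theorem \ref{recip}. Define
$$Y^\sharp=\{y\in Y:B(y,Y)=0\}.$$
This is a Galois-stable lattice containing $NY$. Write $T^\sharp\to T$ for the corresponding isogeny of tori.

Choose a finite place $v$ splitting $T$. By \eqref{splitc}, $B$ is symmetric and $\Omega$-invariant. Every root $\phi$ is $\Omega$-conjugate to one of the roots $\beta$ of \S\ref{rankone}. So the Steinberg cocycle of its $SL_2(F_v)$ is $(x,y)^{q_\phi}$ for some $q_\phi\in\M$, and $q_\phi$ is constant on $\Omega$-orbits. This agrees with the notation $q_\alpha$ for simple roots, since $\alpha$ and $\beta$ are conjugate. The order $n_\phi$ of $q_\phi$ is thus independent of $v$, and invariant under $\Omega$ and $\Gal_F$. Put $\tilde\phi=n_\phi^{-1}\phi$ and $\tilde\phi^\vee=n_\phi\phi^\vee$.

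\begin{proposition}\label{dual}
The lattice $Y^\sharp$, with roots $\tilde\phi^\vee$, coroots $\tilde\phi$ and simple roots $\{\tilde\alpha^\vee:\alpha\in\Delta\}$, is a based root datum with Galois action.
\end{proposition}
\begin{proof}
By \eqref{splitc}, \eqref{conj} and $\Omega$-invariance,
\begin{equation}\label{strict}
B(y,\phi^\vee)=\langle\phi,y\rangle q_\phi.
\end{equation}
Hence $\tilde\phi^\vee\in Y^\sharp$, and $\tilde\phi$ is integral on $Y^\sharp$. The reflection defined by $(\tilde\phi,\tilde\phi^\vee)$ is the one defined by $(\phi,\phi^\vee)$. It permutes the modified roots and coroots because $n_\phi$ is $\Omega$-invariant.
\end{proof}

The \defined{dual group} $\tilde G^\vee$ is the pinned complex group with this root datum. Its maximal torus is $\tilde T^\vee=\Hom(Y^\sharp,\CC^\times)$, and $\tilde Z^\vee$ denotes its center. Let $Y^\sharp_\SC$ be the span of the $\tilde\alpha^\vee$. Its torus $T^\sharp_\SC$ is induced, with one factor $\Res_{L/F}\mathbb G_m$ for each Galois orbit in $\Delta$. The dual torus of $T^\sharp_\SC$ is $\tilde T^\vee_\ad=\tilde T^\vee/\tilde Z^\vee$.

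\subsection{The splitting over the modified coroots}
Fix $\alpha\in\Delta$, with $L,K,G_\alpha$ as in \S\ref{rankone}. Write $n=n_\alpha$ and $q=q_\alpha$.

\begin{lemma}\label{comm}
Let $P\to T$ be a homomorphism from an induced torus. For $t$ in the image of $P(\A)$ and $x\in\A_L^\times$, we have $c(t,h_\alpha(x))=(\alpha(t),x)^q$.
\end{lemma}
\begin{proof}
Both sides are reciprocity laws between $P$ and $\Res_{L/F}\mathbb G_m$. By \eqref{strict} and its Galois conjugates they agree at completely split places, so they have the same form. They are equal by the last assertion of Theorem \ref{recip}.
\end{proof}

The pullback of $\tilde G$ to $G_\alpha(\A_K)$ has a unique character $\nu$ with $\nu(z)=z^n$ for $z\in C$, and $\nu$ takes values in $C$. Indeed, at each place the pushout by $z\mapsto z^n$ splits, by (M1) and (M2). It splits uniquely because the local groups are perfect. The resulting local characters are trivial on almost all integral subgroups, which are also perfect, so their product is defined. Since $G_\alpha(K)$ is perfect, $\nu\circ\sigma=1$. For $g\in G_\alpha(\A_K)$, the element
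$$\langle g\rangle=\tilde g^{\,n}\,\nu(\tilde g)^{-1}$$
is therefore a canonical lift of $g^n$. It equals $\sigma(g^n)$ if $g$ is rational.

If $n$ is odd, put $u(x)=1$. If $n$ is even, choose a nontrivial character $\psi$ of $\A_K/K$. Let $\gamma_K,\gamma_L$ be the normalized Weil indices for $\psi$ and $\psi\circ\operatorname{Tr}_{L/K}$. They are trivial on squares and on principal ideles, and satisfy $\gamma(xy)=\gamma(x)\gamma(y)(x,y)_2$ \cite{Weil}. Put
$$u(x)=\gamma_L(x)\,\gamma_K(\Nm_{L/K}x),\qquad x\in\A_L^\times.$$
Both factors have square $(x,-1)_2$, so $u(x)=\pm1\in C$. Scaling $\psi$ by $a$ multiplies both by $(x,a)_2$, so $u$ is independent of $\psi$. Define
$$s_\alpha(x)=u(x)\,\langle h_\alpha(x)\rangle\in\tilde T.$$

\begin{proposition}\label{split}
The map $s_\alpha$ is a continuous homomorphism lifting $x\mapsto h_\alpha(x^n)$, and it agrees with $\sigma$ on $L^\times$. Let $l/k$ be a completion of $L/K$.
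\begin{enumerate}
\item If $l=k$, then $s_\alpha(x)=\tilde h_\alpha(x^n)$ for all $x\in l^\times$.
\item If $l\ne k$, then $s_\alpha(x)=\tilde h_\beta(x^n)$ for all $x\in\Nm_{l/k}l^\times$.
\end{enumerate}
\end{proposition}
\begin{proof}
Continuity and agreement with $\sigma$ follow from the construction. We have
$$\langle h_\alpha(xy)\rangle=\langle h_\alpha(x)\rangle\langle h_\alpha(y)\rangle\,c(h_\alpha(y),h_\alpha(x))^{n(n-1)/2}.$$
Now $\alpha(h_\alpha(y))$ is $y^2$ in type I and $y^2/\bar y$ in type II. By Lemma \ref{comm}, the last factor is $(x,\bar y)_2$ if $n$ is even and $\alpha$ has type II, and is $1$ otherwise. For even $n$,
$$\frac{u(xy)}{u(x)u(y)}=(x,y)_{2,L}\,(\Nm x,\Nm y)_{2,K}=(x,y\Nm y)_{2,L}.$$
This is also $1$ in type I and $(x,\bar y)_2$ in type II. So $s_\alpha$ is a homomorphism.

In case (1) the root $\alpha$ has its own $SL_2(k)$, conjugate to that of $\beta$. Write $\tilde h$ for $\tilde h_\alpha$ in case (1) and for $\tilde h_\beta$ in case (2). As $\nu$ is trivial on unipotent lifts,
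$$\langle h_\alpha(x)\rangle=\tilde h(x)^n=\tilde h(x^n)\,\big((x,x)^q\big)^{n(n-1)/2},\qquad x\in k^\times,$$
with symbols taken over $k$. The last factor is $1$ for odd $n$ and $(x,-1)_2$ for even $n$. It remains to see that $u(x)=(x,-1)_2$ for even $n$.

In case (1), $u(x)=\gamma_k(x)^2=(x,-1)_2$. In case (2), write $l=k(\sqrt\delta)$. The form $\operatorname{Tr}_{l/k}(xz^2)$ is $\langle2x,2x\delta\rangle$, whence
$$u(x)=\gamma_l(x)=\frac{\gamma_k(2x)\gamma_k(2x\delta)}{\gamma_k(2)\gamma_k(2\delta)}=(x,-\delta)_2.$$
This equals $(x,-1)_2$ because $x$ is a norm.
\end{proof}

\subsection{Genuine automorphic characters}
Let $\tilde T^\sharp$ be the pullback of the cover to $T^\sharp(\A)$. Fix a finite set $S$ of places such that $\tilde T^\sharp_v$ has central image in $\tilde T_v$ for all $v\notin S$. Such a set exists by Theorem \ref{recip}, since $B(Y^\sharp,Y)=0$. One may take $S=\emptyset$ if $G$ splits over a cyclic extension, or is simply connected or adjoint.

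Let $H$ be the closure of $T^\sharp(F)T^\sharp(\A^S)$, an open subgroup of $T^\sharp(\A)$ by Lemma \ref{res}. The commutator pairing is trivial on $T^\sharp(F)\times T^\sharp(F)$ and on $T^\sharp(\A^S)\times T^\sharp(\A)$. So the preimage $\tilde H$ of $H$ is commutative. A \defined{genuine automorphic character} is a genuine character of $\tilde H/\sigma(T^\sharp(F))$. Such characters exist, since $C$ is a closed subgroup of this locally compact abelian group. Any two differ by the restriction of a character of $T^\sharp(\A)/T^\sharp(F)$.

By weak approximation, $T^\sharp_\SC(\A)$ maps into $H$. The $s_\alpha$ therefore combine into a homomorphism
$$s\colon T^\sharp_\SC(\A)\to\tilde H,$$
which lies over $T^\sharp_\SC\to T^\sharp$ and agrees with $\sigma$ on rational points.

For $v\notin S$, the group $\Omega_v$ acts on $\tilde T^\sharp_v$ by conjugation. For $w\in\Omega_v$, the map $w-1\colon Y^\sharp\to Y^\sharp_\SC$ defines a homomorphism $T^\sharp\to T^\sharp_\SC$ over $F_v$.

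\begin{corollary}\label{weyl}
If $w\in\Omega_v$ is a simple reflection and $\tilde t\in\tilde T^\sharp_v$, then $w(\tilde t)=\tilde t\cdot s((w-1)t)$.
\end{corollary}
\begin{proof}
The reflection corresponds to the $\Gal_v$-orbit of some $\alpha\in\Delta$, hence to a completion $l/k$ of $L/K$. Put $x=\Nm_{l/k}\tilde\alpha(t)$. Then $(w-1)t$ is the element $x^{-1}$ of the factor $l^\times$ of $T^\sharp_\SC(F_v)$. If $l=k$, then $w$ is represented by $\tilde w_\alpha(1)$ and $\alpha(t)=x^n$. Otherwise it is represented by $\tilde w_\beta(1)$ and $\beta(t)=x^n$. Apply \eqref{conj}, for $\alpha$ or $\beta$ respectively, and Proposition \ref{split}.
\end{proof}

\section{L-groups and parameters}

\subsection{Axioms}
We use the Langlands correspondence for tori \cite{Lan,Lab}. It identifies $H^1(\W_v,\tilde T^\vee)$ with the characters of $T^\sharp(F_v)$, and maps $H^1(\W_F,\tilde T^\vee)$ onto the characters of $T^\sharp(\A)/T^\sharp(F)$. It is functorial in the torus and compatible with localization. For induced tori it is the bijection given by Shapiro's lemma and class field theory. All cocycles and sections are continuous.

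Consider an extension of locally compact groups $\tilde G^\vee\Into\LG\Onto\W_F$. Suppose that an element over $\omega\in\W_F$ acts on $\tilde G^\vee$ by the pinned action of $\omega$ followed by an inner automorphism. The stabilizer of the standard Borel pair is then an extension $\tilde T^\vee\Into\LT\Onto\W_F$.

\begin{definition}\label{axioms}
An \defined{L-group} of $\tilde G$ is such an extension, together with a bijection $\chi_v\mapsto\varphi_{\chi_v}$ for each $v\notin S$, from genuine characters of $\tilde T^\sharp_v$ to $\tilde T^\vee$-conjugacy classes of sections $\W_v\to\LT$. We require the following.
\begin{enumerate}
\item[(L1)] Twisting $\chi_v$ by a character of $T^\sharp(F_v)$ multiplies $\varphi_{\chi_v}$ by the corresponding cocycle.
\item[(L2)] Suppose that $\alpha\in\Delta$ is defined over $F_v$, and that $\omega\in\W_v$ maps to $x\in F_v^\times$. Then $\varphi_{\chi_v}(\omega)$ acts on the root space of $\tilde\alpha^\vee$ by $\chi_v(\tilde h_\alpha(x^{n_\alpha}))$. Here $\tilde h_\alpha(x^{n_\alpha})$ is viewed in $\tilde T^\sharp_v$, over $\tilde\alpha^\vee(x)$.
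\item[(L3)] A family $(\chi_v)_{v\notin S}$ comes from a genuine automorphic character if and only if $(\varphi_{\chi_v})_{v\notin S}$ comes from a section $\W_F\to\LT$.
\end{enumerate}
An \defined{equivalence} is an isomorphism which is the identity on $\tilde G^\vee$ and on $\W_F$, and respects the bijections.
\end{definition}

\subsection{The L-group of a cover}

\begin{thm}\label{main}
Every cover has an L-group, and any two are equivalent. The self-equivalences, modulo conjugation by $\tilde Z^\vee$, form the group
$$\ker\Big(H^1(\W_F,\tilde Z^\vee)\to\prod_{v\notin S}H^1(\W_v,\tilde Z^\vee)\Big).$$
This group is finite, and is trivial if $G$ splits over a cyclic extension.
\end{thm}
\begin{proof}
\emph{Existence.} Choose a genuine automorphic character $\chi$. Then $\chi\circ s$ is an automorphic character of the induced torus $T^\sharp_\SC$. Choose a cocycle $a\in Z^1(\W_F,\tilde T^\vee_\ad)$ representing it, and put
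$$\LG=\tilde G^\vee\rtimes_a\W_F,\qquad\text{where $\omega$ acts by }\Int(a(\omega))\circ\omega.$$
Every genuine character of $\tilde T^\sharp_v$ is $\chi_v\xi$ for a unique character $\xi$ of $T^\sharp(F_v)$. If $\xi$ has cocycle $b$, define $\varphi_{\chi_v\xi}(\omega)=b(\omega)\rtimes\omega$. Axioms (L1) and (L3) follow from the correspondence for $T^\sharp$. The section $\varphi_{\chi_v\xi}$ acts on $\tilde G^\vee$ through the $\tilde T^\vee_\ad$-valued cocycle $ba$, which represents $(\chi_v\xi)\circ s$. So (L2) follows from Proposition \ref{split}(1).

\emph{Uniqueness.} Let $\mathcal L$ be any L-group. By (L3) it has a section $\varphi$ whose localizations are the $\varphi_{\chi_v}$. This identifies $\mathcal L$ with $\tilde G^\vee\rtimes_{a'}\W_F$ for some $a'\in Z^1(\W_F,\tilde T^\vee_\ad)$. The class of $a'$ amounts to a Hecke character of $L$ for each Galois orbit of simple roots $\alpha$.

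By (L2) for the conjugates of $\alpha$, and Proposition \ref{split}(1), this character agrees with $\chi\circ s_\alpha$ at almost all places of $L$ of degree one over $F$. These places have Dirichlet density one, so the two characters are equal. Thus $a'$ is cohomologous to $a$. After conjugating $\varphi$ by $\tilde T^\vee$, we have $a'=a$. The resulting isomorphism $\mathcal L\cong\LG$ respects the parameter of each $\chi_v$, and hence all parameters by (L1).

\emph{Self-equivalences.} An automorphism of the extension is multiplication by a cocycle $z\in Z^1(\W_F,\tilde Z^\vee)$. Coboundaries give the conjugations by $\tilde Z^\vee$. The automorphism respects the bijections exactly when $z$ is trivial in $H^1(\W_v,\tilde T^\vee)$ for all $v\notin S$. Since $\W_v$ permutes a basis of $Y^\sharp_\SC$, the group $(\tilde T^\vee_\ad)^{\W_v}$ is connected. So $(\tilde T^\vee)^{\W_v}$ maps onto it, and $H^1(\W_v,\tilde Z^\vee)\to H^1(\W_v,\tilde T^\vee)$ is injective. This gives the stated kernel.

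Let $E$ be the splitting field of $T$. A class in the kernel restricts to a homomorphism $\W_E\to\tilde Z^\vee$ which is trivial at almost all places, hence trivial. So the class lies in the finite group $H^1(\Gal(E/F),\tilde Z^\vee)$. If $\Gal(E/F)$ is cyclic, it is the decomposition group of some $v\notin S$, and the class vanishes.
\end{proof}

By uniqueness, enlarging $S$ does not change $\LG$. Nor does changing the Borel pair. Two pairs are conjugate under $G(F)$, which acts on the cover preserving $\sigma$, and $T(F)$ acts trivially on $\tilde T^\sharp_v$ for $v\notin S$.

\subsection{Well-aligned functoriality}
Following \cite[\S1.3]{W15}, call $\iota\colon G_1\to G_2$ \defined{well-aligned} if it has normal image and central scheme-theoretic kernel, respects the Borel pairs, realizes $\tilde G_1$ as the pullback of $\tilde G_2$, and satisfies $\iota(Y_1^\sharp)\subset Y_2^\sharp$. We use one set $S$ for both covers.

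\begin{proposition}\label{funct}
A well-aligned homomorphism induces a homomorphism $\LG_2\to\LG_1$ over $\W_F$ taking $\varphi_{\chi_v}$ to $\varphi_{\chi_v\circ\iota}$. Up to equivalences, it is canonical and compatible with composition. If $M$ is a standard Levi subgroup of $G$, there is an embedding ${}^{\mathsf L}\tilde M\Into\LG$ respecting the $\varphi_{\chi_v}$.
\end{proposition}
\begin{proof}
The map $\iota$ identifies the groups $G_\alpha$ of $G_1$ with some of those of $G_2$. It therefore respects $n_\alpha$ and $s_\alpha$. The map of root data gives a pinned, Galois-equivariant homomorphism $\iota^\vee\colon\tilde G_2^\vee\to\tilde G_1^\vee$, as in \cite[\S2.3]{W15}.

Construct $\LG_2$ from a pair $(\chi,a)$. We may construct $\LG_1$ from $(\chi\circ\iota,\iota^\vee\circ a)$. Then $\iota^\vee\rtimes\mathrm{id}$ is the required map, and these maps compose. Another pair has the form $(\chi\xi,ba)$, where $b\in Z^1(\W_F,\tilde T_2^\vee)$ represents $\xi$. The equivalences $g\rtimes\omega\mapsto gb(\omega)\rtimes\omega$ and $g\rtimes\omega\mapsto g\,\iota^\vee(b(\omega))\rtimes\omega$ intertwine the two maps.

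The cover $\tilde M$ has the same torus, form and lattice as $\tilde G$, and the same $s_\alpha$ for its simple roots. So $\tilde M^\vee\rtimes_a\W_F$ is an L-group of $\tilde M$.
\end{proof}

\subsection{Spherical representations}

\begin{lemma}\label{equiv}
For $v\notin S$, the bijection $\chi_v\mapsto\varphi_{\chi_v}$ is $\Omega_v$-equivariant.
\end{lemma}
\begin{proof}
Use the model built from $(\chi,a)$. By (L1) it suffices to treat the local component $\chi_v$ of $\chi$ and a simple reflection $w$. Let $\dot w\in\tilde G^\vee$ be a representative fixed by the pinned action of $\W_v$ \cite[Lemma 6.2]{Borel}. Then
$$\dot w^{-1}(1\rtimes\omega)\dot w=\dot w^{-1}\Int(a(\omega))(\dot w)\rtimes\omega=\big(a(\omega)\circ(w-1)\big)\rtimes\omega.$$
The cocycle on the right represents $\chi_v\circ s\circ(w-1)$. By Corollary \ref{weyl} this character is $(\chi_v\circ w)/\chi_v$.
\end{proof}

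For almost all $v$, the cocycle $a$ and the pinned action are trivial on inertia. A parameter $\W_v\to\LG$ is then \defined{unramified} if it is $\omega\mapsto1\rtimes\omega$ on inertia and semisimple at Frobenius. Changing the model affects this notion at only finitely many places.

\begin{thm}\label{satake}
For almost all $v$, the irreducible genuine representations of $\tilde G_v$ with a nonzero $G_v^\circ$-fixed vector correspond bijectively to the $\Omega_v$-orbits of unramified genuine characters $\chi_v$ of $\tilde T^\sharp_v$. Through $\chi_v\mapsto\varphi_{\chi_v}$, they correspond bijectively to the $\tilde G^\vee$-conjugacy classes of unramified parameters.
\end{thm}
\begin{proof}
Given Theorem \ref{recip}, we can follow the usual argument \cite[\S4.2]{Car}, adapted to covers in \cite{McN,Li,W18a}. Discard finitely many places, so that $G$, $\chi$ and $a$ are unramified, the cover splits over $G_v^\circ$, and the residue characteristic $p$ does not divide $N$. Let $\varpi$ be a uniformizer.

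Let $y\in Y^{\Gal_v}$ and $t=y(\varpi)$. By Lang's theorem, the Kummer map takes $T(\OO_v)$ onto the unramified classes in $H^1(F_v,Y\otimes\mu_N)$. These form the group of Frobenius coinvariants of $Y\otimes\mu_N$. On it, $c_{B,F_v}(t,\cdot)$ is induced, up to sign, by $B(y,\cdot)\colon Y\otimes\mu_N\to C$. Since $c_v=c_{B,F_v}$, the lift $\tilde t$ centralizes $T(\OO_v)$ if and only if $y\in Y^\sharp$.

Let $\mathcal H_T$ and $\mathcal H_G$ be the spherical Hecke algebras of functions transforming under $C$ by $z\mapsto z^{-1}$. By the previous paragraph, $\mathcal H_T$ has a basis indexed by $(Y^\sharp)^{\Gal_v}=T^\sharp(F_v)/T^\sharp(\OO_v)$. It is commutative, and its characters are the unramified genuine characters of $\tilde T^\sharp_v$.

The splitting over $G_v^\circ$ and its conjugate by $\tilde t$ differ by a $C$-valued character of $G_v^\circ\cap t^{-1}G_v^\circ t$. The double coset of $t$ supports a nonzero element of $\mathcal H_G$ exactly when this character is trivial. The intersection is generated by $T(\OO_v)$ and pro-$p$ subgroups, so this again means $y\in Y^\sharp$. By the Cartan decomposition, $\mathcal H_G$ has a basis indexed by $(Y^\sharp)^{\Gal_v}/\Omega_v$.

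The Satake transform $\mathcal Sf(\tilde t)=\delta_{TU}(t)^{1/2}\int_{U(F_v)}f(\tilde tu)\,du$ is an algebra homomorphism $\mathcal H_G\to\mathcal H_T$. For regular $\tilde t$ in the image of $\tilde T^\sharp_v$, it equals the normalized orbital integral of $f$ over $G(F_v)/T(F_v)$. That integral is defined because $\tilde t$ is central in $\tilde T_v$. Such elements meet every $T(\OO_v)$-coset in the support of $\mathcal Sf$, so $\mathcal Sf$ is $\Omega_v$-invariant.

The usual support estimates take place in $G(F_v)$, and show that $\mathcal S$ is triangular for the dominance order. Its diagonal entries are nonzero, each being an integral over a single coset of $U(\OO_v)$. Each $\Omega_v$-orbit supports at most a line of invariants in $\mathcal H_T$. Hence $\mathcal S\colon\mathcal H_G\to\mathcal H_T^{\Omega_v}$ is an isomorphism, which proves the first assertion.

By (L1), unramified genuine characters correspond to $\tilde T^\vee$-conjugacy classes in $\tilde T^\vee\rtimes_a\mathrm{Fr}$. This is $\Omega_v$-equivariant by Lemma \ref{equiv}. A lift of $a(\mathrm{Fr})$ to $\tilde T^\vee$ identifies $\tilde G^\vee\rtimes_a\mathrm{Fr}$ with the pinned coset $\tilde G^\vee\rtimes\mathrm{Fr}$, compatibly with conjugation. By \cite[Lemma 6.5]{Borel}, the $\Omega_v$-orbits of these classes are in bijection with the semisimple $\tilde G^\vee$-classes in that coset.
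\end{proof}

Thus a genuine automorphic representation of any cover has Satake parameters at almost all places, and a partial Euler product for each finite-dimensional representation of $\LG$.

\subsection{Local fields}
In this subsection $F$ is a nonarchimedean local field, and $\tilde G$ is any topological central extension of $G(F)$ by $C$. The lattice must now be part of the data, since the lattice of a global cover is not determined by one local component (Example \ref{half}). The integers $n_\alpha$ and the maps $s_\alpha$ are defined by the same local formulas as before. Call a Galois-stable lattice $Y^\sharp\subset Y$ of finite index \defined{admissible} if it contains every $\tilde\alpha^\vee$, every $\tilde\alpha$ is integral on it, and $\tilde T^\sharp$ has central image in $\tilde T$.

\begin{thm}\label{local}
Admissible lattices exist. For each of them there is an extension $\tilde G^\vee\Into\LG\Onto\W_F$ with a bijection $\chi\mapsto\varphi_\chi$ satisfying \textup{(L1)}, such that $\varphi_\chi$ acts on $\tilde G^\vee$ through a cocycle representing $\chi\circ s$. These data are unique up to an equivalence which is unique up to conjugation by $\tilde Z^\vee$. The bijection is equivariant for the relative Weyl group.
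\end{thm}
\begin{proof}
Write the simply connected cover of the derived group as $\prod\Res_{k_i/F}G_i$, with $G_i$ absolutely almost simple. By (M2) and Moore's classification for $SL_2(k_i)$, the pullback of $\tilde G$ to $G_i(k_i)$ is a pushout of a Brylinski--Deligne cover. Choose a quasisplit model of $G_i$ over a dense global subfield of $k_i$ containing all its roots of unity. The adjoint torus $T_i^\ad$ acts on the Brylinski--Deligne extension \cite[4.10]{BD}. We obtain a global cover of $G_i\rtimes T_i^\ad$, a group whose maximal torus is induced.

Since $G_i(k_i)$ is perfect, its automorphisms have at most one lift to the cover. So $t\in T(F)$ acts there as its image in $T_i^\ad(k_i)$ does. Localizing the results of \S\ref{dualsec} now gives three facts. The $\tilde\alpha$ are integral on $Y^\sharp_\SC$; Proposition \ref{split} holds; and $c(t,h_\alpha(x))=(\alpha(t),x)^{q_\alpha}$ for all $t\in T(F)$.

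In particular the characters $c(t,\cdot)$ are trivial on the image of $T^\sharp_\SC(F)$. There are finitely many of them, as $T(F)/T(F)^N$ is finite. By local duality they are classes in $H^1(F,\Hom(Y,\QQ/\ZZ))$, and they come from $H^1(F,\Hom(Y/Y^\sharp_\SC,\QQ/\ZZ))$. So they come from $H^1(F,\Hom(Y/Y^\sharp,\QQ/\ZZ))$, where $Y^\sharp=Y^\sharp_\SC+mY$ for a sufficiently divisible multiple $m$ of $N$. This lattice is admissible.

Given an admissible lattice, choose a genuine character $\chi$ of $\tilde T^\sharp$ and a cocycle $a$ representing $\chi\circ s$. Put $\LG=\tilde G^\vee\rtimes_a\W_F$, with parameters as in Theorem \ref{main}. Any other solution is identified with this one by its section $\varphi_\chi$. Uniqueness of the equivalence follows from the injectivity of $H^1(\W_F,\tilde Z^\vee)\to H^1(\W_F,\tilde T^\vee)$. The proofs of Corollary \ref{weyl} and Lemma \ref{equiv} apply unchanged.
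\end{proof}

\section{Specific cases}

\subsection{Brylinski--Deligne covers}\label{BDcase}
Let $F$ be global again. Suppose that $\tilde G$ comes from an extension by $K_2$ with quadratic form $Q$, an integer $n$, and an isomorphism $\epsilon\colon\mu_n\to C$. Write $B_Q$ for the bilinear form of $Q$. The formulas of \cite[\S\S3--4]{BD} at a split place give $B=\pm B_Q\,\epsilon$ and $q_\phi=\pm Q(\phi^\vee)\,\epsilon$. Thus $Y^\sharp=Y_{Q,n}$ and $n_\phi=n/\gcd(n,Q(\phi^\vee))$, and the dual group is that of \cite{W15}. By \cite[\S1.3]{W16} one may take $S=\emptyset$.

Suppose moreover that $G$ is split. The L-groups of \cite{W18a} and \cite{GG} agree \cite{W18b}. They differ from that of \cite{W15} by the signs $r_\alpha=(-1)^{Q(\alpha^\vee)n_\alpha(n_\alpha-1)/2}$ in the splitting over the modified coroots. For them, (L1) and (L3) are the local and global parameterization for split tori \cite[Part 3]{W18a}, and (L2) is Gao's formula for the adjoint action \cite{Gao}. By Theorem \ref{main}, their pullback to $\W_F$ is $\LG$.

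\subsection{A trivial cover with a nontrivial gerbe}
Let $SU_{2,2}$ be the quasisplit special unitary group for $\QQ(i)/\QQ$. Let $G$ be the quotient of $SU_{2,2}\times SL_2$ by the center of $SU_{2,2}$, embedded by $z\mapsto(z,z^2)$.

\begin{proposition}\label{counter}
There is an extension $G'$ of $G$ by $K_2$ whose double cover is the trivial cover, but for which the L-group of \cite{W15} is not equivalent to the Langlands L-group of $G$. They remain inequivalent after pullback to $\W_\QQ$ or $\W_{\mathbb R}$.
\end{proposition}
\begin{proof}
The lattice $Y$ is generated by the simple coroots $\alpha_1^\vee,\alpha_2^\vee,\alpha_3^\vee$ of $SU_{2,2}$, the coroot $\alpha_4^\vee$ of $SL_2$, and
$$\lambda=\tfrac14(3\alpha_1^\vee+2\alpha_2^\vee+\alpha_3^\vee+2\alpha_4^\vee).$$
Complex conjugation $\kappa$ exchanges $\alpha_1^\vee$ and $\alpha_3^\vee$, and $\kappa\lambda=\sum_k\alpha_k^\vee-\lambda$. Let $Q_0$ be the Weyl-invariant quadratic form with values $2,2,2,1$ on the simple coroots. It is Galois-invariant. It is integral on $Y$, because $Q_0(\lambda)=1$ and $B_{Q_0}(\alpha_k^\vee,y)=Q_0(\alpha_k^\vee)\langle\alpha_k,y\rangle$.

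Let $D_0$ be the central extension of $Y$ by $\bar\QQ^\times$ generated by lifts $d_1,\dots,d_4,\ell$ of these generators. They commute except that $d_4\ell=-\ell d_4$, and they satisfy $\ell^4=d_1^3d_2^2d_3d_4^2$. The commutator of $D_0$ is $(-1)^{B_{Q_0}}$. Put $d=d_1d_2d_3d_4$. Let $\Gal_{\QQ(i)}$ fix the five generators, and let $\kappa$ act semilinearly by
$$d_1\leftrightarrow d_3,\qquad d_2\mapsto d_2,\qquad d_4\mapsto d_4,\qquad\ell\mapsto i\,\ell^{-1}d.$$
This respects the relations, since $(i\ell^{-1}d)^4=\ell^{-4}d^4$. It is an involution, since $\kappa^2(\ell)=-d^{-1}\ell d=\ell$.

A rational pinning gives elements $[e_k]$ over the simple coroots in the canonical extension of the coroot lattice $Y_\SC$, as in \cite[\S3.3]{W15}. They commute, and Galois permutes them. Define $f([e_k])=d_k$. By \cite[Theorem 7.2]{BD}, the triple $(Q_0,D_0,f)$ comes from an extension $G_0'$ of $G$ by $K_2$.

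Let $G'$ be the Baer sum of $G_0'$ with itself, and take $n=2$. The quadratic Hilbert symbols kill $2K_2$, so the resulting cover, with its rational splitting, is trivial. We have $Q=2Q_0$, $Y_{Q,2}=Y$ and $n_\alpha=1$. The metaGalois twist of \cite{W15} is trivial, because $Q/2$ is integral. Hence the stabilizer of the pinning in the L-group of \cite{W15} is the fundamental group of its gerbe, an extension of $\Gal_\QQ$ by $\tilde Z^\vee=\Hom(Y/Y_\SC,\CC^\times)$. This center is cyclic of order $4$, and $\kappa$ inverts it.

The second invariant $D$ of $G'$ is the pushout of $D_0$ by squaring. It is commutative, and in it $\kappa(\ell)=-\ell^{-1}d$. The Whittaker object is given by the rational splitting $\alpha_k^\vee\mapsto d_k$ over $Y_\SC$. Extend this to a splitting $j$ of $D$ by $j(\lambda)=\ell$. Then $t\mapsto t^2j$, for $t\in\Hom(Y,\bar\QQ^\times)$, defines an object of the gerbe over $\QQ(i)$.

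We have $(\kappa j)(\lambda)=\kappa(d\ell^{-1})=-\ell$. So $\kappa j=zj$, where $z$ is the character of $Y/Y_\SC$ with $z(\lambda)=-1$. An isomorphism between our object and its conjugate is given by a square root of $z$ that is trivial on $Y_\SC$. Take $\tau$ with $\tau(\lambda)=i$. Then $(\kappa\tau)(\lambda)=\kappa(i^{-1})=i$. So the corresponding lift of $\kappa$ to the fundamental group has square $\tau\cdot\kappa\tau=z\ne1$. As $\kappa$ inverts $\tilde Z^\vee$, every lift of $\kappa$ has square $z$.

A section over $\W_{\mathbb R}$ would be trivial on the connected group $\CC^\times$, and would give a lift of order two. So the stabilizer of the pinning does not split over $\W_{\mathbb R}$. In the Langlands L-group the stabilizer of every pinning splits.
\end{proof}

The signs $r_\alpha$ are all $1$ here, so inserting them does not affect the example. For the trivial cover we may take $a=1$, and our $\LG$ is the Langlands L-group.

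\subsection{Covers of no algebraic origin}\label{exotic}

\begin{example}\label{half}
Let $T=SO_2$ over $\QQ$. The Kummer map $\partial\colon T(k)\to k^\times/k^{\times2}$ takes values in the norms from $k\otimes\QQ(i)$. So $(\partial t,\partial t')_2$ is alternating at every place, and is trivial at $\infty$ and at primes $p\equiv3\bmod4$.

At those places put $f_v=1$. For $p\equiv1\bmod4$, let $f_p$ be the quartic Hilbert symbol on $T(\QQ_p)\cong\QQ_p^\times$, embedded in $\CC^\times$. At $2$, choose a $\{\pm1\}$-valued bimultiplicative $f_2$ on $\partial T(\QQ_2)$ with commutator $(\ ,\ )_2$. The cocycle $\prod f_v$ has commutator $(\partial t,\partial t')_2$, so it is symmetric on $T(\QQ)$. There it is inflated from an abelian extension of $T(\QQ)/T(\QQ)^4$ of exponent dividing $16$. Hence it splits over $T(\QQ)$ once $C$ is enlarged to $\mu_{16}(\CC)$.

We obtain a cover with $Y^\sharp=2Y$, although its component at $3$ is trivial. For a Brylinski--Deligne or \'etale cover, $B$ is the bilinear form of a Galois-invariant quadratic form $Y\to\M$. Such a form on this $Y$ takes values in $\M^{\Gal_\QQ}$, which is killed by $2$. This forces $B=0$. So our cover is of neither kind, even after enlarging $C$.
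\end{example}

\begin{example}\label{noGal}
Let $F$ be imaginary quadratic, and let $\eta$ be a Hecke character with $\eta_\infty(z)=z/|z|$. Then
$$\tilde G=\{(g,z)\in GL_2(\A)\times\CC^\times:z^2=\eta(\det g)\}\big/\{(x,\eta(x)):x\in\A^\times\}$$
is a double cover of $PGL_2$, with $\sigma(g)=(g,1)$ and $\tilde G^\vee=SL_2(\CC)$. The genuine automorphic character $\chi(\operatorname{diag}(x_1,x_2),z)=z/\eta(x_2)$ has $\chi\circ s=\eta$. So the stabilizer of the pinning in $\LG$ is $\{(z,\omega)\in\CC^\times\times\W_F:z^2\eta(\omega)=1\}$. This does not split over the connected group $\W_\infty=\CC^\times$. Therefore $\LG$ is not the pullback of any extension of $\Gal_F$.
\end{example}

\end{document}
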